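# Symplectic mapping class groups of del Pezzo surfaces, and a counterexample with ten blow-ups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symplectic mapping class group of a monotone del Pezzo surface of degree 3, 2 or 1 is the orbifold fundamental group of its moduli space. For the cubic surface we determine the whole homotopy type of the symplectomorphism group. Together with work of Li, Li and Wu, this determines the symplectic Torelli group of every symplectic form on $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ with $n\le 9$. For each $n\ge10$ we construct forms without Lagrangian spheres whose symplectic Torelli groups surject onto free abelian groups of arbitrarily large rank. So Donaldson's question on generation by squared Dehn twists has a negative answer for rational surfaces.

## 1. Introduction

Let $X_n=\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$, with standard homology basis $H,E_1,\dots,E_n$. We identify $H_2$ with $H^2$ and put $c=3H-\sum E_i$. Let $\mathrm{Symp}_h\subset\mathrm{Symp}$ be the subgroup acting trivially on homology. Its group of components is the *symplectic Torelli group*.

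For $4\le n\le 8$, let $\omega_n$ be a symplectic form in class $c$, so that $(X_n,\omega_n)$ is the monotone del Pezzo surface of degree $9-n$. Let $U_n$ be the space of $n$ ordered points of $\mathbb{CP}^2$ in general position, modulo $PGL_3(\mathbb C)$. This smooth quasi-projective variety is the fine moduli space of marked del Pezzo surfaces. The Weyl group $W_n$ of isometries of $H_2(X_n)$ fixing $c$ acts on it, and $\mathcal M_n=[U_n/W_n]$ is the moduli stack. Anticanonical Kähler forms on the universal family give monodromy maps
$$\mu_n:U_n\to B\mathrm{Symp}_h(X_n,\omega_n),\qquad \mathcal M_n\to B\mathrm{Symp}(X_n,\omega_n).$$

### Previous results

For monotone forms with $n\le5$, the homotopy type of $\mathrm{Symp}$ is known by work of Gromov, Abreu–McDuff, Lalonde–Pinsonnault, Seidel and Evans [Gr, AM, LP, Se, Ev]. Li, Li and Wu computed the Torelli group of every form for $n\le4$ [LLW1] and $n=5$ [LLW2].

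The strongest general result is [LLW3]. It treats *positive* rational surfaces, those with $c_1\cdot[\omega]>0$, which include all forms with $n\le9$. Such a form has type $\mathbb A$, $\mathbb D$ or $\mathbb E$, according to the root system of its Lagrangian spheres. That paper proves generation by Dehn twists, shows that the Torelli group is trivial in type $\mathbb A$, and computes it in terms of sphere braid groups in type $\mathbb D$. It reduces type $\mathbb E_k$ to the monotone surface $X_k$, for $k=6,7,8$.

Two problems remained.

1. Determine the groups for the monotone $X_6,X_7,X_8$. Even their finite generation is posed as a question in [LLW3, §1.3]. See also [Se] and [KSW, §8.4].
2. Decide whether the Torelli group of every rational surface is generated by squared Dehn twists (Donaldson's question), or at least is trivial for generic forms [LLW2, §1]. Negative answers to Donaldson's question are known on non-rational manifolds; see for example [Sm, AB, YZ].

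### New results

We solve both problems.

**Theorem A.** *For $n=6,7,8$, monodromy gives isomorphisms*
$$\pi_1(U_n)\cong\pi_0\mathrm{Symp}_h(X_n,\omega_n),\qquad \pi_1^{\rm orb}(\mathcal M_n)\cong\pi_0\mathrm{Symp}(X_n,\omega_n).$$
*Moreover, $\mu_6$ is a weak homotopy equivalence, and $\mu_7$ is surjective on $\pi_2$.*

For cubic surfaces, explicit presentations of $\pi_1^{\rm orb}(\mathcal M_6)$ are given in [Lo, ABL].

**Corollary B.**

1. *The Hamiltonian group of the monotone cubic surface is weakly contractible.*
2. *A positive rational surface of type $\mathbb E_k$ has symplectic Torelli group $\pi_1(U_k)$. Hence the Torelli group of every positive rational surface is determined, and is finitely presented.*
3. *For $n=6,7,8$, every Lagrangian sphere in $(X_n,\omega_n)$ is Hamiltonian isotopic to a vanishing cycle of an algebraic nodal degeneration.*

**Theorem C.** *For every $n\ge10$ and $r\ge1$ there is a symplectic form $\omega$ on $X_n$ such that the areas of $H,E_1,\dots,E_n$ are linearly independent over $\mathbb Q$ and $\pi_0\mathrm{Symp}(X_n,\omega)$ surjects onto $\mathbb Z^r$. For $n=10$, every rationally independent class in a nonempty open subset of $H^2(X_{10};\mathbb R)$ contains a Kähler form with this property.*

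Such a form has no Lagrangian spheres, and $\mathrm{Symp}=\mathrm{Symp}_h$. So both parts of Problem 2 have a negative answer. By [LLW3], the bound $n\ge10$ is sharp.

We do not determine the higher homotopy groups for $n=7,8$, nor the full groups in Theorem C.

### Methods

We prove Theorem A by blowing up one point at a time, in the algebraic and almost complex categories simultaneously. The new point must avoid the lines and, at the last step, an almost complex analogue of the ramification curve of the anticanonical map. The complement of these curves changes topology when three lines meet or two become tangent, so forgetting the point is not a fibration. We show that these degenerations do not affect the fundamental group of the homotopy fibre. Comparisons between symplectic blow-ups and point configurations also underlie [Se, LP, AKP].

Theorem C uses Kronheimer's invariant [Kr] and the deflation argument of Smirnov [Sm]. Our loops are elliptic twists in the sense of Shevchishin–Smirnov [SS]. The new point is that Halphen pencils supply arbitrarily many independent loops, while wall crossing allows at most four relations among their invariants.

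A map is called *$k$-connected* if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$.

## 2. Almost complex del Pezzo surfaces

### 2.1 Standard facts

All almost complex structures are smooth. Besides Gromov compactness and gluing [MS], we use the following.

**(F1) Intersections and adjunction** [MW, MS]. A local intersection number of curves with no common component is at least the product of their multiplicities. An irreducible curve of class $A$ and geometric genus $g$ satisfies
$$A^2-c_1\cdot A+2=2g+2\sum_p\delta_p.$$
At a point of multiplicity $\mu$ we have $2\delta_p\ge\mu(\mu-1)$. If $\delta_p=1$, then $p$ is a node or an ordinary cusp. An ordinary cusp has a parametrization $(t^2,t^3)+O(|t|^4)$ in coordinates with $J(p)=i$.

**(F2) Automatic regularity** [HLS, IS1]. Let $u$ be a simple $J$-sphere with $b$ critical points, counted with multiplicity. Its normal operator acts on a line bundle of degree $k=c_1(u)-2-b$, and $u$ is regular if $k\ge-1$. If $k=0$, the normal operator has two-dimensional kernel, whose nonzero elements vanish nowhere. If $k=-1$, the kernel of the full linearized operator consists of the sections $du(v)$, where $v$ is a meromorphic vector field with poles bounded by the critical divisor.

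**(F3) Rational surfaces** [McD, LL1]. Symplectic blow-downs of rational surfaces are rational. Up to diffeomorphism, all symplectic forms on $X_n$ are deformation equivalent, and cohomologous forms are diffeomorphic. Suppose $c_1=c$ and $4\le n\le8$. Then each *exceptional class* ($A^2=-1$, $c\cdot A=1$) has Gromov–Witten invariant one. Each class in the $W_n$-orbit of $H-E_1$ has invariant one through a point. Finally, $\mathrm{Symp}(X_n,\omega_n)$ surjects onto $W_n$, since Dehn twists realize the generating reflections.

**(F4) Tame inflation** (McDuff, Buşe; see [CPP, Lemma 1.1]). Suppose $\omega$ tames $J$ and $Z$ is an embedded $J$-curve. Then $[\omega]+t[Z]$ contains a form taming $J$ for all $t\ge0$ if $Z^2\ge0$, and for $0\le t<\omega(Z)$ if $Z^2=-1$.

The space $\mathcal J$ of structures tamed by a fixed form $\omega$ is an open convex set in Cayley coordinates centred at any $J\in\mathcal J$. Indeed, its points are the structures $(1+S)J(1+S)^{-1}$ with $SJ=-JS$ and
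$$\omega(v+Sv,\,Jv+SJv)>0\quad\text{for all } v\ne0,$$
and the left side is concave in $S$. We always interpolate between structures in these coordinates. A plane that is complex for two structures is complex for their interpolations.

### 2.2 The locus that cannot be blown up

Let $4\le n\le8$. A *marked surface* is an almost complex manifold $(X,J)$ diffeomorphic to $X_n$, with an isometry $H_2(X)\cong H_2(X_n)$ taking $c_1(J)$ to $c$. Call it *Fano* if some symplectic form in class $c$ tames $J$. Every class $A$ satisfies
$$A^2\equiv c\cdot A \pmod 2,\qquad A^2\le \frac{(c\cdot A)^2}{9-n},\tag{1}$$
with equality in the second formula only if $A$ is proportional to $c$.

On a Fano surface an exceptional class has the least possible area, so it cannot bubble. It is therefore represented by a unique embedded $J$-sphere, which depends smoothly on $J$. We call these spheres *lines*. For $n\le7$, (1) and adjunction show that every curve of area one is a line.

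Let $n=7$. An *anticanonical curve* is an effective $J$-holomorphic cycle in class $c$. It has area two. So it is either reduced and irreducible, or a sum $L+L'$ of two distinct lines with $L\cdot L'=2$. In the second case we call $L,L'$ *conjugate*. A singular irreducible anticanonical curve is rational and has exactly one singular point, a node or an ordinary cusp. Distinct anticanonical curves have no common component, and their intersection number is two.

Let $R_J$ be the set of singular points of anticanonical curves. Define
$$\Delta_J=\begin{cases}\text{the union of the lines},& n\le6,\\ \text{the union of the lines and }R_J,& n=7.\end{cases}$$

**Lemma 2.1.**

(a) *A point $p\in R_J$ is singular on a unique anticanonical curve $C$, and every line through $p$ is a component of $C$.*

(b) *Suppose $J_k\to J$ in $C^0$ with uniformly bounded first derivatives, $J$ is Fano, and $p_k\to p$. If $p_k\in\Delta_{J_k}$, then $p\in\Delta_J$. If $p_k\in R_{J_k}$, then $p\in R_J$, and the corresponding anticanonical curves converge.*

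*Proof.* Two anticanonical curves singular at $p$ would have intersection number at least four. A line through $p$ not contained in $C$ would have $L\cdot C\ge2$, whereas $L\cdot c=1$. This proves (a).

For (b), apply Gromov compactness, in the form allowing $C^0$ convergence of the structures [IS2]. Lines converge to lines. Singular anticanonical curves are images of genus zero stable maps, and they subconverge to an anticanonical curve $C$, which is reduced. Near a smooth point of $C$, elliptic estimates give $C^1$ convergence of a single embedded branch. So $p$ cannot be a smooth point of $C$, and (a) identifies the limit. ∎

**Lemma 2.2.** *Let $(X,J)$ be a marked surface with $4\le n\le8$. If $J$ is tamed by some symplectic form $\omega$, and every nonconstant $J$-sphere has positive Chern number, then $J$ is Fano.*

*Proof.* Let $F$ lie in the $W_n$-orbit of $H-E_1$. A reducible stable sphere in class $F$ has two nonconstant components, each of Chern number one. By (1) and adjunction, each component class is exceptional, or else $n=8$ and the class is $c$. The second case is impossible, since $(F-c)^2=-3$ violates adjunction.

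There are only finitely many irreducible curves in exceptional classes. By (F3), a point outside them lies on an irreducible sphere of class $F$, which is embedded by adjunction. By (F4) and convexity of the set of taming forms, every class $\epsilon[\omega]+\sum t_FF$ with $\epsilon>0$ and $t_F\ge0$ contains a form taming $J$.

The representation of $W_n$ on $c^\perp$ is irreducible and nontrivial. So the classes $F$ span $H^2(X;\mathbb R)$, and their sum is a positive multiple of $c$. Thus $c$ is interior to the cone they generate, and $c-\epsilon[\omega]$ lies in that cone for small $\epsilon$. ∎

**Lemma 2.3.** *Let $(X,J)$ be a marked surface with $4\le n\le7$, integrable near $p$. Its complex blow-up $(\tilde X,\tilde J)$ at $p$ is Fano if and only if $J$ is Fano and $p\notin\Delta_J$.*

*Proof.* Write $\pi:\tilde X\to X$ for the blow-down and $\Sigma$ for the exceptional sphere.

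Suppose $\omega$ tames $J$, $[\omega]=c$ and $p\notin\Delta_J$. Choose a closed $(1,1)$-form $\theta$ supported near $\Sigma$, equal close to $\Sigma$ to the pullback of its Fubini–Study form. Then $\pi^*\omega+\epsilon\theta$ tames $\tilde J$ for small $\epsilon>0$.

A simple $\tilde J$-sphere with nonpositive Chern number would project to a curve of class $A$ with multiplicity $\mu\ge k:=c\cdot A\ge1$ at $p$. If $k=1$, this is a line through $p$. If $k\ge2$, then
$$k^2-k\le\mu^2-\mu\le A^2-k+2\le \frac{k^2}{9-n}-k+2.$$
This forces $n=7$, $k=\mu=2$ and $A=c$, so $p\in R_J$. Both cases are excluded, and Lemma 2.2 applies.

Conversely, let $\tilde\omega$ be an anticanonical form taming $\tilde J$. We first construct a form taming $J$. Near $\Sigma$, identify $\tilde X$ with the blow-up of $\mathbb C^2$, and let $\mathrm{pr}$ be the projection to $\Sigma$. The Kähler form
$$\omega_1=\pi^*\omega_{\mathbb C^2}+\mathrm{pr}^*(\tilde\omega|_\Sigma)$$
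has the same restriction to $\Sigma$ as $\tilde\omega$. Hence $\omega_1-\tilde\omega=d\sigma$ with $|\sigma|=O(\rho)$, where $\rho$ is the distance to $\Sigma$. Take a logarithmic cutoff $\chi$, equal to one near $\Sigma$, with $\rho|d\chi|$ uniformly small. Then
$$\tilde\omega+d(\chi\sigma)=(1-\chi)\tilde\omega+\chi\omega_1+d\chi\wedge\sigma$$
tames $\tilde J$ and equals $\omega_1$ near $\Sigma$.

On $\mathbb C^2\setminus0$ we have $\mathrm{pr}^*(\tilde\omega|_\Sigma)=dd^c\varphi$, where $\varphi$ is plurisubharmonic and tends to $-\infty$ at $0$. Replace $\varphi$ by a regularized maximum of $\varphi$ and a very negative constant. The resulting form extends over $p$ and tames $J$.

Proper transforms of $J$-spheres have positive Chern number, so the spheres themselves do. By Lemma 2.2, $J$ is Fano. A line through $p$, or an irreducible anticanonical curve singular at $p$ when $n=7$, would have proper transform of Chern number zero. Hence $p\notin\Delta_J$. ∎

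### 2.3 Families

Consider the following kinds of smooth families.

- $M_n$: families of marked Fano surfaces.
- $P_n$, for $n\le7$: such families with a section $p$ avoiding $\Delta_J$.
- $P_n'$: families as in $P_n$ with a *flat chart*. This is the germ along the section of a smooth family of local biholomorphisms $(T_pX,0)\to(X,p)$ with derivative the identity.

We use the same letters for the classifying spaces, that is, the realizations of the simplicial groupoids of families over simplices.

Put $G_n=\mathrm{Symp}_h(X_n,\omega_n)$, let $\mathcal J$ be the space of $\omega_n$-tame structures, and set
$$\mathcal P=\{(J,p)\in\mathcal J\times X_n: p\notin\Delta_J\}.$$
This set is open by Lemma 2.1. The anticanonical forms taming a given structure form a convex set, so every family has a contractible choice of such forms on its fibres. Moser's theorem and (F3) then identify the classifying spaces with homotopy quotients:
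$$M_n\simeq\mathcal J/\!\!/G_n\simeq BG_n,\qquad P_n\simeq\mathcal P/\!\!/G_n.\tag{2}$$
In particular, the homotopy fibre of $P_n\to M_n$ is $\mathcal P$.

**Proposition 2.4.** *Forgetting the chart and blowing up give weak equivalences $P_n\leftarrow P_n'\to M_{n+1}$.*

*Proof.* For each map, take a family in the target over a disc, with a lift to $P_n'$ near the boundary. It suffices to deform the family, relative to the boundary, so that the lift extends.

For $P_n$, use a partition of unity to extend the given charts to smooth charts $e:(T_pX,0)\to(X,p)$ with derivative the identity. The structures $J$ and $e_*(J|_{T_pX})$ agree at $p$. Interpolate between them using a cutoff on a ball of radius $\epsilon$. This deformation is $O(\epsilon)$ in $C^0$, bounded in $C^1$, and constant near the boundary of the disc. For small $\epsilon$ it preserves tameness and, by Lemma 2.1(b), the condition $p\notin\Delta_J$. At its end, $e$ is a flat chart.

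For $M_{n+1}$, let $\Sigma$ be the line of class $E_{n+1}$ in each fibre. The complex-linear part of the normal operator makes its normal bundle $\mathcal L$ holomorphic, of degree $-1$. The total space of $\mathcal L$ is canonically the blow-up at the origin of $H^0(\Sigma,\mathcal L^*)^*$. Extend the given charts to tubular neighbourhoods $e:\mathcal L\to X$ with complex-linear derivative along $\Sigma$. The same interpolation, now in an $\epsilon$-neighbourhood of $\Sigma$, makes $e$ holomorphic near $\Sigma$ and preserves tameness. We can then blow down. By Lemma 2.3, the result is a family in $P_n'$. ∎

## 3. The local structure of $\Delta$

Fix $4\le n\le7$ and write $X=X_n$. Let $\Delta=(\mathcal J\times X)\setminus\mathcal P$. Let $q:\mathcal P\to\mathcal J$ be the projection, with fibres $Y_J=X\setminus\Delta_J$.

An *accident* is a point where three lines meet or two lines are tangent. Applying (1) to sums of two or three lines shows the following.

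- There are no accidents for $n\le5$.
- Distinct lines have intersection number at most one, unless $n=7$ and they are conjugate.

By Lemma 2.1(a), no third line passes through an intersection point of conjugate lines. So three concurrent lines are pairwise transverse, and their common point is not in $R_J$.

For each triple of exceptional classes, and for each conjugate pair, call the set of $J$ having the corresponding accident a *wall*. Let $\mathcal J^\circ$ be the complement of these finitely many walls.

**Lemma 3.1.** *Each wall is a closed submanifold of real codimension two, and any two walls are transverse.*

*Proof.* Let $L$ be a line and $x\in L$. Variations of $J$ supported in any given open set meeting $L$ move $L$ in every normal direction at $x$. Indeed, restrict the normal operator to sections vanishing at $x$. By unique continuation, a nonzero element of its cokernel cannot vanish on an open set. We may also choose the support disjoint from all other lines.

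Near a triple point, choose coordinates depending smoothly on $J$ in which the lines are $x=0$, $y=0$ and $y=h_J(x)$. Here $h_J$ is a local diffeomorphism. After replacing $x$ by $h_J(0)-h_J(x)$, the union of the lines is
$$xy(x+y-\lambda)=0,\qquad\lambda=h_J(0).\tag{3}$$
The wall is $\lambda=0$.

Near a tangency, choose coordinates with $L=\{y=0\}$, with $J=i$ along $L$, and with $L'=\{y=h_J(x)\}$. At zeros of $h_J$, its derivative is complex linear. At the tangency, $h_J=ax^2+O(|x|^3)$ with $a\ne0$, because $L\cdot L'=2$. For nearby $J$, the equation $\partial h_J/\partial x=0$ therefore has a unique small solution $x(J)$. The wall is $h_J(x(J))=0$.

In both cases, moving any one of the lines involved changes the defining function submersively. Given two different walls, some line is involved in one and not in the other. This proves transversality. ∎

The walls are locally zero sets of submersions to finite-dimensional spaces, so the usual general position arguments apply to them.

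Call $(J,p)$ a *product point* if it has a neighbourhood in $\mathcal J\times X$ that is homeomorphic, over a neighbourhood $O$ of $J$, to a product $O\times V$, with $\Delta$ corresponding to $O\times\Delta_0$ for some $\Delta_0\subset V$.

**Proposition 3.2.** *If $p$ is not an accident of $J$, then $(J,p)$ is a product point. Away from the intersection points of conjugate lines, $R_J$ is a $C^1$ surface.*

*Proof.* If $p\notin R_J$, then near $(J,p)$ the set $\Delta$ consists of at most two smoothly varying transverse lines, and the claim is clear.

Suppose $p\in R_J$, with anticanonical curve $C$. By Lemma 2.1, the only lines near $p$ are deformations of components of $C$. Also, for $J'$ near $J$, the points of $R_{J'}$ near $p$ are the singular points there of anticanonical curves near $C$.

*Case 1: $C$ is irreducible and nodal.* By (F2), the nearby $J'$-spheres form a smooth family of real dimension two, depending smoothly on $J'$. The position of the node is an immersion of this family into $X$. For if the node is stationary to first order, the normal section vanishes at its preimages, and hence vanishes identically. So $R_{J'}$ is locally a smoothly varying smooth surface.

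*Case 2: $C$ is cuspidal.* Parametrize $C$ by $u$, with $u(t)=(t^2,t^3)+O(|t|^4)$. By (F2), $u$ is regular. Its infinitesimal deformations are the sections $du(v)$, where $v$ has at most a simple pole at $0$.

For $v=\alpha\partial_t+(\beta/2t)\partial_t$, the derivative of $du(v)$ at $0$ is $(2\alpha,3\beta/2)$. So the condition $du(0)=0$ is cut out transversely. We obtain cuspidal $J'$-spheres $u_0$ depending smoothly on $J'$. Choose coordinates, depending smoothly on $J'$, in which $u_0=(t^2,t^3)+O(|t|^4)$.

Modulo reparametrization, the nearby $J'$-spheres form a smooth family $u_s$, for small $s\in\mathbb C$, whose first-order term in $s$ is $du_0((s/2t)\partial_t)$. Thus
$$u_s(t)=\left(t^2+s,\ t^3+\tfrac32st\right)+O\left(|t|^4+|s||t|^2+|s|^2\right).$$
Put $t=\epsilon\tau$ and $s=\epsilon^2\sigma$ with $|\sigma|=1$, and divide the two coordinates by $\epsilon^2$ and $\epsilon^3$. The result extends smoothly to $\epsilon=0$, where it equals $(\tau^2+\sigma,\tau^3+\frac32\sigma\tau)$. This curve has a transverse double point at $(-\sigma/2,0)$.

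By the implicit function theorem, the unique singular point of $u_s$ is
$$\nu(s)=\left(-\tfrac12\epsilon^2\sigma+\epsilon^3g_1,\ \epsilon^4g_2\right),$$
with $g_1,g_2$ smooth in $(J',\epsilon,\sigma)$. So $\nu(s)$ differs from $(-s/2,0)$ by a term of size $O(|s|^{3/2})$ whose derivative is $O(|s|^{1/2})$, uniformly in $J'$. Hence $R_{J'}$ is locally a $C^1$ graph over the first coordinate, varying continuously with $J'$. This gives a product chart.

*Case 3: $C=L+L'$, and the lines meet transversely at $p$ and at a second point $p'$.* Choose coordinates near $p$, depending on $J'$, with $L=\{y=0\}$ and $L'=\{x=0\}$. Take a small neighbourhood $O$ of $J$ and a small closed ball $B_0$ about $p$. Let $\mathcal N$ be the space of pairs $(J',C')$, where $J'\in O$ and $C'$ is an anticanonical $J'$-curve singular at a point of $B_0$. By Lemma 2.1, $\mathcal N$ is proper over $O$.

Suppose irreducible curves converge to $C$ and their singular points converge to $p$. Then their domains pinch at $p'$, since otherwise they would have a second singular point near $p'$. So, if $O$ and $B_0$ are small, each curve of $\mathcal N$ meets a fixed bidisc about $p$ in two $C^1$-small graphs. These are a *horizontal* graph $y=a(x)$ and a *vertical* graph $x=b(y)$.

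Take two distinct curves of $\mathcal N$ for the same $J'$. The horizontal graph of each meets the vertical graph of the other. This accounts for their whole intersection number. Therefore their horizontal graphs are disjoint, and so are their vertical graphs.

It follows that
$$e:\mathcal N\to O\times\mathbb C,\qquad (J',C')\mapsto(J',a(0))$$
is a proper continuous injection. The curves singular on $\partial B_0$ have closed image, which misses $(J,0)$. After shrinking $O$, choose a connected product neighbourhood $O\times D$ of $(J,0)$ missing that image.

By (F2), $e$ is open at irreducible curves whose node is in the interior of $B_0$. So its image in the connected set $O\times(D\setminus0)$ is open and closed. It is nonempty, by gluing $L$ to $L'$ at $p'$. We have thus parametrized the nearby curves continuously as $C_s$, $s\in D$, with $C_0=L+L'$.

Let $\Psi_{J'}(s,t)$ be the intersection point of the horizontal graph of $C_s$ with the vertical graph of $C_t$. It is continuous in $(J',s,t)$ and injective in $(s,t)$. By invariance of domain, these maps form a chart over $O$. In this chart, near $p$,
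$$L=\{s=0\},\qquad L'=\{t=0\},\qquad R_{J'}=\{s=t\}.$$
So $(J,p)$ is a product point. ∎

In particular, each $\Delta_J$ is a closed countable union of $C^1$ surfaces and points. Hence **every fibre $Y_J$ is nonempty and connected**.

**Lemma 3.3.** *The map $q$ is a Serre fibration over $\mathcal J^\circ$.*

*Proof.* Fix $J_*\in\mathcal J^\circ$. Cover $\{J_*\}\times X$ by finitely many product charts, and take a subordinate partition of unity $\rho_1,\dots,\rho_k$ on $X$. For $J,J'$ near $J_*$ and $x\in Y_J$, put
$$J_i=J+(\rho_1(x)+\dots+\rho_i(x))(J'-J).$$
Transport $x$ successively from the fibre over $J_{i-1}$ to the fibre over $J_i$, using the $i$-th chart. If $J,J'$ are close enough to $J_*$, all these steps are defined, by compactness of $X$. We get a continuous function $s(J,x,J')\in Y_{J'}$ with $s(J,x,J)=x$. This function lifts homotopies over a neighbourhood of $J_*$, and being a Serre fibration is a local property. ∎

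**Remark 3.4.** Suppose $J_*$ has a single accident, inside a closed coordinate ball or bidisc $B$. Suppose that near $\partial B$ the set $\Delta$ is a smooth family of disjoint surfaces transverse to $\partial B$. Product charts there can be chosen to preserve $B$. The same proof then shows that the families $Y_J\setminus\operatorname{int}B$ and $Y_J\cap\partial B$ are Serre fibrations over a whole neighbourhood of $J_*$.

## 4. The topology of $\mathcal P$

We begin with a variant of an argument of Zariski and Nori [No, Lemma 1.5].

**Lemma 4.1.** *Let $f:T\to B$ be a map to a connected manifold, with path connected fibres and with local sections near every point of $B$. Suppose $f$ is a Serre fibration outside a closed set $Z$ that is a finite union of submanifolds of codimension at least two. For $b\notin Z$, the map from $f^{-1}(b)$ to the homotopy fibre is surjective on $\pi_1$.*

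*Proof.* A loop in the homotopy fibre is a loop $\gamma$ in $T$ together with a disc in $B$ bounding $f\gamma$. We may assume that the disc meets $Z$ in finitely many interior points. Choose local sections over small discs about these points, and join the small discs to the base point by disjoint arcs. Since the fibres are connected, the arcs lift to paths from the base point of $T$ to the chosen sections.

Each resulting lifted lasso, together with its small disc, is trivial in the homotopy fibre, because that disc lifts. The rest of the large disc is a homotopy in $B\setminus Z$ from $f\gamma$ to the product of the lassos. Lifting this homotopy expresses the given element as a product of lifted lassos and a loop in $f^{-1}(b)$. ∎

At a point lying on exactly one wall, a *box* means a small contractible neighbourhood $O\cong D\times O'$ that meets this wall in $0\times O'$ and meets no other wall. Here $D$ is a disc in $\mathbb C$.

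**Lemma 4.2.** *Let $O$ be a sufficiently small box at a triple-point wall, and let $b\in O\cap\mathcal J^\circ$. Then $Y_b\to q^{-1}(O)$ is 2-connected.*

*Proof.* Use the coordinates (3) on a closed ball $B$, with $\lambda\in D$ much smaller than the radius of $B$. Put
$$Z=\{(x,y,\lambda)\in B\times D: xy(x+y-\lambda)\ne0\},$$
and let $Z_\lambda$ be its slice at $\lambda=\lambda(b)\neq0$. By Remark 3.4, $q^{-1}(O)$ is weakly equivalent to the homotopy pushout of $Y_b\leftarrow Z_\lambda\to Z$.

The space $Z$ is the complement of three independent hyperplanes in a convex neighbourhood of $0\in\mathbb C^3$. So $Z\simeq(S^1)^3$. The slice $Z_\lambda$ is homotopy equivalent to the complement of three general lines in $\mathbb C^2$, whose fundamental group is free abelian on the three meridians. Thus $Z_\lambda\to Z$ is an isomorphism on $\pi_1$. It is 2-connected because $\pi_2(Z)=0$. Homotopy pushouts preserve 2-connected maps. ∎

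**Lemma 4.3.** *Let $n=7$, let $O$ be a sufficiently small box at a tangency wall $\mathcal W$, and let $b\in O\cap\mathcal J^\circ$. Then $\pi_1(Y_b)\to\pi_1(q^{-1}(O))$ is an isomorphism.*

*Proof. Step 1: reduction to one point in each component of the wall.* For small $O$ there is a constant section $O\times\{p_0\}\subset\mathcal P$. By Lemma 3.3,
$$\pi_1(q^{-1}(O\setminus\mathcal W))=\pi_1(Y_b)\rtimes\mathbb Z.$$
The factor $\mathbb Z$ is generated by a loop in the section. This loop is a meridian of the connected codimension two submanifold $q^{-1}(O\cap\mathcal W)$. Restoring that submanifold kills exactly the normal closure of the meridian. So it suffices to show that the meridian acts trivially on $\pi_1(Y_b)$.

This action is part of the action of $\pi_1(q^{-1}(\mathcal J^\circ))$ on the fundamental group of the fibre. Let $\mathcal W^\circ$ be $\mathcal W$ minus the other walls. Each component of $\mathcal W^\circ$ has connected preimage under $q$, so all meridians of that preimage are conjugate up to inversion. It therefore suffices to check triviality at one point of each component of $\mathcal W^\circ$.

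*Step 2: making $J$ standard near the tangent pair.* Consider the complex del Pezzo surfaces
$$S_\lambda:\quad w^2=(x^2-\lambda z^2)^2+\ell z^3+\ell^4,\qquad|\lambda|\text{ small},$$
which are double covers of the plane with coordinates $[x:\ell:z]$. On $S_0$, the curve $C_0=\{\ell=0\}$ is a pair of conjugate lines tangent at one point. Write $I_0$ for the complex structure of $S_0$.

Let $J\in\mathcal W^\circ$, with pair $C=L\cup L'$ tangent at $p$. We claim there is a diffeomorphism $\phi$ from a neighbourhood of $C_0$ to a neighbourhood of $C$, taking $C_0$ to $C$, such that $\omega_7$ tames $\phi_*I_0$.

Near $p$, choose coordinates with $J(p)=i$, $L=\{y=0\}$ and $L'=\{y=h(x)\}$, where $h=x^2+O(|x|^3)$. Every real cubic form on $\mathbb C$ is a combination of $\operatorname{Re}x^2$ and $\operatorname{Im}x^2$ with linear coefficients. By Taylor's theorem, $h(x)=M(x)x^2$ for a smooth real $2\times2$ matrix $M$ with $M(0)=1$. The germ of $C_0$ is biholomorphic to $y(y-x^2)=0$. So $(x,y)\mapsto(x,M(x)y)$ defines $\phi$ near the tangency. Its derivative there is complex linear, which gives tameness nearby.

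Extend this germ to orientation-preserving diffeomorphisms of the two components and to oriented isomorphisms of their normal bundles. This is possible because all the normal bundles have degree $-1$. It remains to choose the off-diagonal part of $d\phi$ along each component. In the splitting $TL\oplus TL^{\omega_7}$, the structure $\phi_*I_0$ is upper triangular. Its off-diagonal block depends affinely on this choice and can be made zero. Tameness is a convex condition on that block, and it holds when the block is zero. A partition of unity and the tubular neighbourhood theorem now give $\phi$.

Interpolate from $J$ to $\phi_*I_0$ near $C$, using a cutoff. The curve $C$ stays holomorphic, so this is a path in $\mathcal W$. By the proof of Lemma 3.1, we can perturb its endpoint away from $C$ so that it lies on no other wall. The other walls have codimension two in $\mathcal W$. So we have found a point $J_0$, in the same component of $\mathcal W^\circ$ as $J$, that equals $\phi_*I_0$ near $C$.

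*Step 3: the model computation.* Trivialize the family $S_\lambda$ smoothly, transplant its complex structures by $\phi$, and cut off to $J_0$. This gives tame structures $J_\lambda$ agreeing with those of $S_\lambda$ on a fixed neighbourhood of $C$.

By Lemma 2.1, $\Delta_{J_\lambda}$ near $p$ is determined by curves in that neighbourhood. It therefore agrees with the corresponding set in $S_\lambda$, where $R$ is the ramification curve $w=0$. With $z=1$, the functions $(x,w)$ are local coordinates, and
$$\Delta_{J_\lambda}=\{w(w-x^2+\lambda)(w+x^2-\lambda)=0\}.$$
In particular, the $\lambda$-disc is transverse to $\mathcal W$.

Take $B=\{|x|\le\rho,\ |w|\le\rho\}$, with $\rho$ small and $0<|\lambda|\ll\rho^2$. Apply Lemma 4.1 to the projection of $B\setminus\Delta_{J_\lambda}$ to the $x$-disc. It shows that $\pi_1(B\setminus\Delta_{J_\lambda})$ is generated by loops in $\{x=\rho\}\subset\partial B$. By van Kampen's theorem, $\pi_1(Y_{J_\lambda}\setminus\operatorname{int}B)$ surjects onto $\pi_1(Y_{J_\lambda})$.

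By Remark 3.4, the spaces $Y_{J_\lambda}\setminus\operatorname{int}B$ form a fibration over the whole $\lambda$-disc. So a meridian in a constant section outside $B$ acts trivially on their fundamental group. It therefore acts trivially on $\pi_1(Y_{J_\lambda})$. ∎

**Proposition 4.4.** *For $b\in\mathcal J^\circ$, the inclusion $Y_b\to\mathcal P$ is a weak equivalence if $n=4,5$, is 2-connected if $n=6$, and is bijective on $\pi_0$ and $\pi_1$ if $n=7$.*

*Proof.* For $n\le5$, the map $q$ is a Serre fibration over the contractible space $\mathcal J$.

Let $n=6$ or $7$. Remove from $\mathcal J$ the pairwise intersections of walls, and call the result $\mathcal B$. Put $T=q^{-1}(\mathcal B)$. The removed sets have codimension four. So $\mathcal B$ is 2-connected and $T\to\mathcal P$ is 3-connected.

Let $\mathcal O$ be the basis of $\mathcal B$ consisting of the contractible open subsets of $\mathcal J^\circ$ and the boxes of Lemmas 4.2 and 4.3. Write $T_O=q^{-1}(O)$; these spaces are connected. For $O_1\subset O_2$ in $\mathcal O$, compare both with a fibre over a point of $O_1\cap\mathcal J^\circ$. This shows that $T_{O_1}\to T_{O_2}$ is an isomorphism on $\pi_1$, and is 2-connected if $n=6$.

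Since $\mathcal O$ is a basis, $T\simeq\operatorname{hocolim}_{\mathcal O}T_O$, and the nerve of $\mathcal O$ is weakly equivalent to $\mathcal B$ [DI, §4]. Let $\tau T_O$ be the classifying space of the fundamental groupoid of $T_O$. Homotopy colimits preserve connectivity, so $\operatorname{hocolim}T_O\to\operatorname{hocolim}\tau T_O$ is 2-connected. All maps in the diagram $\tau T_O$ are weak equivalences. By the lemma underlying Quillen's Theorem B [Qu, §1],
$$\tau T_O\to\operatorname{hocolim}\tau T_O\to\mathcal B$$
is a homotopy fibre sequence. As $\mathcal B$ is 2-connected, $\pi_1(T_O)\cong\pi_1(T)$. Taking $b\in O\subset\mathcal J^\circ$ proves the statement about $\pi_1$.

For $n=6$, pass to the universal cover $\tilde T$. The preimages $\tilde T_O$ are connected and simply connected. In the homology spectral sequence of their homotopy colimit, $E^2_{2,0}=H_2(\mathcal B)=0$ and $E^2_{1,1}=0$. So the images of the groups $H_2(\tilde T_O)$ generate $H_2(\tilde T)$. These images all coincide, because the transition maps are surjective and $\mathcal O$ is connected. By the Hurewicz theorem, each $\pi_2(T_O)\to\pi_2(T)$ is surjective. ∎

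## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Let $4\le n\le7$. The variety $U_{n+1}$ is the complement of $\Delta$ in the universal surface over $U_n$. The resulting pointed family over $U_{n+1}$ admits a flat chart: patch fibrewise holomorphic coordinate maps to $T_pX$ using a partition of unity on the base. Proposition 2.4 and (2) give a homotopy commutative square
$$\begin{array}{ccc}U_{n+1}&\xrightarrow{\ \mu_{n+1}\ }&P_n\simeq BG_{n+1}\\ \downarrow&&\downarrow\\ U_n&\xrightarrow{\ \mu_n\ }&M_n\simeq BG_n.\end{array}\tag{4}$$

A general point $u\in U_n$ has no accidents. To see this, it suffices to show that each accident defines a proper subvariety. If $n=7$ and three lines have pairwise intersection numbers one, then $L_1+L_2+L_3-c$ is an exceptional class orthogonal to all three. So the triple comes from a triangle on a cubic surface. The Weyl groups act transitively on such triangles and on conjugate pairs. It is therefore enough to note two facts about general points $p_i$ in the plane. The lines $p_1p_2$, $p_3p_4$, $p_5p_6$ are not concurrent. The line $p_6p_7$ is not tangent to the conic through $p_1,\dots,p_5$.

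Let $Y_u$ and $\Phi$ be the fibre and the homotopy fibre of the left map of (4) at such a point $u$. The square gives maps
$$Y_u\to\Phi\to\mathcal P,$$
whose composite is the inclusion in Proposition 4.4. For $n\le5$, the first map is a weak equivalence, because $U_{n+1}\to U_n$ is a fibre bundle. For $n=6,7$, it is surjective on $\pi_1$ by Lemma 4.1. Consequently $\Phi\to\mathcal P$ is

- a weak equivalence for $n=4,5$;
- 2-connected for $n=6$;
- bijective on $\pi_0$ and $\pi_1$ for $n=7$.

Now $U_4$ is a point and $G_4$ is weakly contractible [Ev], so $\mu_4$ is a weak equivalence. Apply the five lemma to the homotopy sequences of (4). For $n=4,5$, it shows that $\mu_5$ and $\mu_6$ are weak equivalences. For $n=6$, it shows that $\mu_7$ is 2-connected. For $n=7$, we have
$$\begin{array}{ccccccccc}\pi_2U_7&\to&\pi_1\Phi&\to&\pi_1U_8&\to&\pi_1U_7&\to&1\\ \downarrow&&\downarrow&&\downarrow&&\downarrow\\ \pi_2BG_7&\to&\pi_1\mathcal P&\to&\pi_1BG_8&\to&\pi_1BG_7&\to&1.\end{array}$$
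The first vertical map is onto, and the second and fourth are isomorphisms. So the third is an isomorphism.

Finally, $\pi_1^{\rm orb}(\mathcal M_n)$ and $\pi_0\mathrm{Symp}(X_n,\omega_n)$ are extensions of $W_n$ by $\pi_1(U_n)$ and $\pi_0(G_n)$ respectively. Monodromy respects these extensions, which gives the second isomorphism of the theorem. ∎

*Proof of Corollary B.* (1) The moduli orbifold of smooth cubic surfaces has contractible universal cover [ACT]. So $BG_6\simeq U_6$ is aspherical. The identity component of $G_6$, which is the Hamiltonian group, is therefore weakly contractible.

(2) By [LLW3], the Torelli group of a positive form of type $\mathbb E_k$ is that of the monotone $X_k$. Apply Theorem A. Fundamental groups of smooth quasi-projective varieties are finitely presented, as are the groups found in [LLW3] in types $\mathbb A$ and $\mathbb D$.

(3) The class of a Lagrangian sphere is a root, and $W_n$ is transitive on roots. By [BLW], $\mathrm{Symp}_h$ is transitive on homologous Lagrangian spheres. So every Lagrangian sphere is $\phi(V)$, for a fixed vanishing cycle $V$ and some symplectomorphism $\phi$. By Theorem A, $\phi$ is isotopic to the monodromy of a loop in $\mathcal M_n$. Concatenating this loop with the vanishing path of $V$ proves the claim. ∎

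## 6. Ten or more points: proof of Theorem C

Let $X=X_{10}$, and put
$$\delta=3H-E_1-\dots-E_9,\qquad E=E_{10},\qquad K=E-\delta,\qquad A_j=j\delta-E.$$
Then $A_j^2-K\cdot A_j=-2$. Put $N=r+4$. Choose a rational $\epsilon>0$ so small that $m=3(N+1)\epsilon$ satisfies $2m<1$ and $m^2<3\epsilon$.

Let $a$ be a rationally independent class sufficiently close to $\delta+\epsilon H-mE$. Set $a'=a+(m-\epsilon)E$, which is close to $\delta+\epsilon H-\epsilon E$. Then
$$a\cdot A_j<0,\qquad a'\cdot(K-A_j)<0\qquad(1\le j\le N),\tag{5}$$
since these numbers are close to $3j\epsilon-m$ and $2\epsilon-3(j+1)\epsilon$.

### 6.1 Discs transverse to the Halphen loci

**Lemma 6.1.** *For each $1\le k\le N$ there is a holomorphic family $X_t$ of ten-point blow-ups of $\mathbb{CP}^2$, over a disc $|t|\le\rho$, with the following properties.*

1. *For $|t|=\rho$, the classes $a$ and $a'$ are Kähler on $X_t$.*
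2. *For $1\le j<k$, no $X_t$ has an effective divisor of class $A_j$.*
3. *The only effective divisor of class $A_k$ in the family is a smooth torus $\Theta\subset X_0$. It does not deform to first order in any nonzero direction of the disc.*

*Proof.* Fix a smooth cubic $C\cong\mathbb C/\Lambda$ with a flex as origin. Choose $\mathbb Z$-linearly independent points $p_1,\dots,p_8\in C$ and a point $\tau$ of exact order $k$. Put
$$p_9(t)=\tau+t-(p_1+\dots+p_8).$$
Let $S_t$ be the blow-up at these nine points. The proper transform of $C$, still written $C$, has class $\delta$. Its normal bundle $\mathcal L_t\in\operatorname{Pic}^0(C)$ corresponds to $-(\tau+t)$.

Consider the exact sequences
$$0\to\mathcal O((j-1)C)\to\mathcal O(jC)\to\mathcal L_t^{\,j}\to0.$$
If none of $\mathcal L_t,\dots,\mathcal L_t^{\,j}$ is trivial, they give $h^0(jC)=1$ and $h^1(jC)=0$. On $S_0$ they give $h^0(kC)=2$. This is the Halphen pencil of index $k$, whose general member is a smooth torus disjoint from $C$.

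Choose a point $p\in\mathbb{CP}^2\setminus C$ on a smooth member, and let $X_t$ be the blow-up of $S_t$ at $p$. Choose $\rho$ so small that, for $0<|t|\le\rho$, the nine points are distinct and $\tau+t$ is not torsion of order at most $N$. Effective divisors of class $A_j$ correspond to members of $|jC|$ through $p$. This proves (2) and the first assertion of (3).

Suppose $\Theta$ deformed to first order in $t$. Its defining section is nowhere zero on $C$, so it would trivialize $\mathcal L_t^{\,k}$ to first order. This is impossible, because $\mathcal L_t^{\,k}$ corresponds to $-kt$.

For (1), note that a class $dH-\sum_{i\le9}b_iE_i\in\delta^\perp$ restricts to
$$-\sum_{i\le8}(b_i-b_9)p_i-b_9(\tau+t)\in\operatorname{Pic}^0(C).$$
So restriction is injective on $\delta^\perp$ for all but countably many $t$. Choose $\rho$ so that the circle $|t|=\rho$ avoids these values. On that circle, every irreducible curve $\Gamma\ne C$ in $S_t$ has $\delta\cdot\Gamma\ge1$.

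Put $L=\delta+\epsilon H$, so that $L^2>6\epsilon>m^2$. Let $\Gamma\subset S_t$ be irreducible, with multiplicity $\mu$ at $p$. We claim that $L\cdot\Gamma>m\mu$.

- If $\Gamma=C$, then $\mu=0$ and $L\cdot C=3\epsilon$.
- If $\Gamma\ne C$ and $\mu\le2$, then $L\cdot\Gamma\ge1>m\mu$.
- If $\mu\ge3$, adjunction gives $\Gamma^2\ge\mu^2-\mu-1\ge\mu^2/2$. The Hodge index theorem then gives $(L\cdot\Gamma)^2\ge L^2\Gamma^2>3\epsilon\mu^2>m^2\mu^2$.

By the Nakai–Moishezon criterion, $L-mE$ and $L-\epsilon E$ are ample on $X_t$ for $|t|=\rho$. The Kähler condition is open in the class and in $t$, and the $N$ circles are compact. So (1) holds for all $a$ sufficiently close to $L-mE$. ∎

By partitions of unity, choose smooth families of Kähler forms $\omega_t$ and $\omega_t'$ on $X_t$ over the whole disc, lying in the classes $a$ and $a'$ on the boundary circle.

Fix a Kähler form $\omega$ on $X$ in class $a$. Let $\mathcal S$ be its component in the space of symplectic forms in class $a$. By (F3), we can trivialize the $k$-th family smoothly so that $\omega_\rho=\omega$. This respects the homology marking, because only the identity isometry fixes $a$. The boundary forms $\omega_t$ then define a loop $\gamma_k$ in $\mathcal S$.

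### 6.2 Seiberg–Witten invariants of loops

For $A\in H^2(X;\mathbb Z)$, let $\mathfrak s_A$ be the spin$^c$ structure with first Chern class $2A-K$. For $A=A_j$, the Seiberg–Witten moduli space has expected dimension $-2$, and the Dirac operator has index zero. Fix a homology orientation.

Since $b^+=1$, the parameters $(g,\eta)$ admitting no reducible solution form two contractible chambers $\Pi^\pm$. A symplectic form $\Omega$ with a compatible metric has *Taubes parameters*, given by $i\eta=F_{A_0}^+-iR\,\Omega$ with $R\gg0$, where $A_0$ is the canonical connection. We label the chambers so that these lie in $\Pi^+$ when $[\Omega]\cdot H>0$.

We use the following facts. The first three are recalled in [Sm, §§3–4]. In (S1) and (S2), $\Omega$ has canonical class $K$, and $R$ can be chosen uniformly in compact families.

**(S1)** If $[\Omega]\cdot A<0$, then $\mathfrak s_A$ has no solutions at the Taubes parameters [Ta].

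**(S2)** For a Kähler form, the solutions at the Taubes parameters correspond to the effective divisors $\Theta$ of class $A$. The Zariski tangent space at $\Theta$ is $H^0(\mathcal O_\Theta(\Theta))$ [FM].

**(S3)** Conjugation identifies the solutions for $\mathfrak s_A$ at $(g,-\eta)$ with those for $\mathfrak s_{K-A}$ at $(g,\eta)$.

**(S4)** Consider a smooth $X$-bundle over $S^2$, with a vertical spin$^c$ structure whose fibrewise Dirac operators $\mathcal D$ have index zero. Its invariants in the two chambers differ by $\pm\langle c_1(\operatorname{ind}\mathcal D),[S^2]\rangle$, with a sign independent of the bundle [LL2, BK].

Let $\gamma=(\Omega_\theta)$ be a loop in $\mathcal S$, and let $1\le j\le N$. By (5) and (S1), $\mathfrak s_{A_j}$ has no solutions along the loop of Taubes parameters of $\gamma$. Fill this loop by a generic disc in $\Pi^+$, and let $Q_j^+(\gamma)$ be the signed count of solutions over the disc. This is Kronheimer's homomorphism $\pi_1(\mathcal S)\to\mathbb Z$ [Kr].

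We define a second count by deflation, following [Sm]. After reordering $E_1,\dots,E_9$, the class $a$ is reduced, so $E$ has least area among the exceptional classes. It is therefore represented by an embedded sphere for every tame almost complex structure ([Pi, Lemma 1.2]; see also [LLW2, §2.2]).

Choose a loop $J_\theta$ tamed by $\Omega_\theta$. By (F4) and convexity, there is a loop of forms $\Omega'_\theta$ in class $a'$ taming $J_\theta$. All these choices are unique up to homotopy. Let $(g_\theta,\eta_\theta)$ be Taubes parameters for $\Omega'_\theta$. By (5), (S1) and (S3), $\mathfrak s_{A_j}$ has no solutions at $(g_\theta,-\eta_\theta)$. Fill this loop in $\Pi^-$, and let $Q_j^-(\gamma)$ be the signed count. We obtain a homomorphism
$$\kappa=(Q_j^+-Q_j^-)_{j=1}^N:\pi_1(\mathcal S)\to\mathbb Z^N.$$

**Lemma 6.2.** *The homomorphism $\kappa$ is surjective.*

*Proof.* We compute $\kappa(\gamma_k)$ using the discs of Kähler forms $\omega_t$ and $\omega'_t$. The class $K-A_j$ is never effective, since $H\cdot(K-A_j)<0$. So $Q_j^-(\gamma_k)=0$ for all $j$. By Lemma 6.1 and (S2), $Q_j^+(\gamma_k)=0$ for $j<k$, and for $j=k$ there is exactly one solution over the disc.

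We check that this solution is regular. The parametrized problem has index zero, so it suffices to show that its linearization has no kernel modulo gauge. Write the spinor as $(\alpha,\beta)$, with $\beta=0$ at the solution, and let $B$ be the connection on the line bundle of class $A_k$. Two of the equations are
$$\bar\partial_B\alpha+\bar\partial_B^*\beta=0,\qquad F_B^{0,2}=\tfrac14\bar\alpha\beta.$$
Apply $\bar\partial_B$ to the first equation and linearize. Every $X_t$ is integrable, so $\bar\partial_B^2=F_B^{0,2}$, and we get
$$\tfrac14|\alpha|^2\dot\beta+\bar\partial_B\bar\partial_B^*\dot\beta=0.$$
Hence $\dot\beta=0$. An element of the kernel therefore gives a first-order deformation of the holomorphic line bundle and its section, that is, of $\Theta$. Its component along the disc vanishes by Lemma 6.1(3). It then vanishes altogether by (S2), because $\Theta^2=-1$.

Thus $Q_k^+(\gamma_k)=\pm1$. The matrix $(\kappa_j(\gamma_k))$ is triangular with diagonal entries $\pm1$. ∎

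**Lemma 6.3.** *The image under $\kappa$ of the loops coming from $\pi_1\mathrm{Diff}_0(X)$ has rank at most four.*

*Proof.* Let $\gamma=(f_\theta^*\omega)$ for a loop $f_\theta$ of diffeomorphisms. Let $\mathcal Z\to S^2$ be the bundle with clutching function $f_\theta$. In both definitions above, choose the boundary data to be the pullbacks by $f_\theta$ of fixed data. Each disc of parameters then extends over the other hemisphere of $S^2$ by constant parameters with no solutions. So $Q_j^\pm(\gamma)$ are the invariants of $\mathcal Z$ in the two chambers.

Since $X$ is simply connected, $H^3(\mathcal Z;\mathbb Z)=0$ and $H^2(\mathcal Z;\mathbb Z)\to H^2(X;\mathbb Z)$ is onto. We can therefore extend $\mathfrak s_{A_0}$ to a vertical spin$^c$ structure with first Chern class $\xi_0$, and extend $\delta$ to a class $\tilde\delta$. Twisting extends $\mathfrak s_{A_j}$, with first Chern class $\xi_j=\xi_0+2j\tilde\delta$. By (S4) and the families index theorem,
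$$\kappa_j(\gamma)=\pm\frac1{48}\int_{\mathcal Z}\left(\xi_j^3-\xi_j\,p_1(T^{\rm vert}\mathcal Z)\right).$$
Up to signs independent of $\gamma$, this is a polynomial in $j$ of degree at most three. Such sequences span a space of dimension at most four. ∎

*Proof of Theorem C.* Rational independence gives $\mathrm{Symp}(X,\omega)=\mathrm{Symp}_h(X,\omega)$. On any rational surface $\mathrm{Symp}_h\subset\mathrm{Diff}_0$; this theorem is due to Shevchishin and is also proved in [LLW2, Appendix A]. Moser's fibration $\mathrm{Symp}(X,\omega)\to\mathrm{Diff}_0(X)\to\mathcal S$ therefore gives
$$\pi_0\mathrm{Symp}(X,\omega)\cong\pi_1(\mathcal S)/\operatorname{im}\pi_1\mathrm{Diff}_0(X).$$
By Lemmas 6.2 and 6.3, this group surjects onto a finitely generated abelian group of rank at least $N-4=r$. This proves the theorem for $n=10$.

For larger $n$, blow up further small balls one at a time, keeping the class reduced and rationally independent. Consider one such step $\tilde X\to X$. The new exceptional class has least area, so it has an embedded representative for every tame structure [Pi]. By [LP], $\mathrm{Symp}(\tilde X)$ is then weakly equivalent to the stabilizer of the ball in $\mathrm{Symp}(X)$. The space of such balls is connected [McD], so this stabilizer meets every component of $\mathrm{Symp}(X)$. Hence $\pi_0\mathrm{Symp}(\tilde X)$ surjects onto $\pi_0\mathrm{Symp}(X)$, and the theorem follows by induction. ∎
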